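# Polynomially many cograph containers in $kP_4$-free graphs, and a dichotomy for maximum list-colorable induced subgraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the independent sets of an $n$-vertex $kP_4$-free graph can be covered by $n^{O(k^3)}$ induced cographs, computable in the same time. It follows that Max-Weight Independent Set, Odd Cycle Transversal, Max-Weight List 2-Colorable Induced Subgraph and List 3-Coloring are polynomial-time solvable on $kP_4$-free graphs for every fixed $k$. The best previous algorithms were quasi-polynomial. We also show that Max-Weight List 3-Colorable Induced Subgraph is NP-hard on $(P_4+P_2)$-free graphs. This completes the P versus NP-hard dichotomy on $H$-free graphs for Odd Cycle Transversal, and for Max-Weight List $r$-Colorable Induced Subgraph for every $r\ge2$.

## 1. Introduction

In Max-Weight List $r$-Colorable Induced Subgraph, abbreviated $\mathrm{MLCIS}_r$, we are given a graph $G$ with nonnegative rational vertex weights and lists $L(v)\subseteq\{1,\dots,r\}$. We seek a maximum-weight set $F$ such that $G[F]$ has a proper coloring from the lists. The case $r=1$ is Max-Weight Independent Set (MWIS). The case $r=2$ contains weighted Odd Cycle Transversal (OCT).

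A graph is *$H$-free* if it has no induced copy of $H$. Running times suppress a factor polynomial in the encoding length of the weights.

### Previous results

Galby, Lima, Munaro and Nikabadi [9] proved that $\mathrm{MLCIS}_r$ is polynomial on $kP_3$-free graphs for all fixed $r,k$. They asked whether OCT is polynomial on $(P_4+P_3)$-free graphs. Henderson, Smith-Roberge, Spirkl and Whitman [13] proved that $\mathrm{MLCIS}_r$ is polynomial on $(P_5+kP_1)$-free graphs; see also [15].

OCT is NP-hard on $H$-free graphs if $H$ is not a disjoint union of paths [4], or if $H$ contains an induced $P_6$ or $P_5+P_2$ [8]. For $r\ge5$, $\mathrm{MLCIS}_r$ is NP-hard on $(P_4+P_2)$-free graphs [7]. These results give a dichotomy for $r\geq 5$. For $r\in\{2,3,4\}$ they leave open cases, in all of which $H$ is an induced subgraph of some $kP_4$.

In September 2026, Galby, Lima, Munaro and Nikabadi [10] solved $\mathrm{MLCIS}_2$ on $kP_4$-free graphs in time $n^{O_k(\log n)}$. They cover the independent sets by $n^{O_k(\log n)}$ induced $P_4$-free subgraphs (cographs). Such a cover also follows from work of Nikabadi and Rzążewski [18]. The use of covers of this kind goes back to Lozin and Mosca [16].

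MWIS and List 3-Coloring are quasi-polynomial whenever a disjoint union of paths is excluded [11, 19]. To our knowledge, neither was known to be polynomial even on $2P_4$-free graphs. MWIS is polynomial on $(2P_4,K_3)$-free graphs [17] and on graphs excluding a disjoint union of claws [3]. List 3-Coloring is polynomial on $P_7$-free graphs [2] and on $(P_6+kP_3)$-free graphs [5]. Jelínek et al. [14] solved 3-Coloring on $(2P_4,C_5)$-free graphs, and identified $2P_4$ and $P_8$ as the two unsolved cases on eight vertices.

### New results

**Theorem 1.** Given an $n$-vertex $kP_4$-free graph $G$, one can compute in time $n^{O(k^3)}$ a family $\mathcal F$ of vertex sets, each inducing a $P_4$-free graph, such that every independent set of $G$ is contained in a member of $\mathcal F$.

**Theorem 2.** $\mathrm{MLCIS}_2$, and hence OCT and MWIS, can be solved in time $n^{O(k^3)}$ on $kP_4$-free graphs.

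**Theorem 3.** For every $r\ge3$, $\mathrm{MLCIS}_r$ is NP-hard on $(P_4+P_2)$-free graphs, even with unit weights.

**Theorem 4 (dichotomy).** Let $H$ be a fixed graph.

1. OCT and $\mathrm{MLCIS}_2$ on $H$-free graphs are polynomial if $H$ is an induced subgraph of $kP_4$ or $P_5+kP_1$ for some $k$, and NP-hard otherwise.
2. For fixed $r\ge3$, $\mathrm{MLCIS}_r$ on $H$-free graphs is polynomial if $H$ is an induced subgraph of $kP_3$ or $P_5+kP_1$ for some $k$, and NP-hard otherwise.

**Theorem 5.** List 3-Coloring can be solved in time $n^{O(k^3)}$ on $kP_4$-free graphs.

**Idea of the proof of Theorem 1.** Fix an independent set $I$. An extremal choice and induction on $k$ give a cograph $S$ such that, for $J=I\cap S$, only boundedly many $P_4$'s can have pairwise disjoint neighborhoods in $J$. If the neighborhoods in $J$ of single vertices were laminar, a piercing theorem would give $O(k)$ vertices of $J$ whose neighborhoods meet every $P_4$. We could then guess these vertices and delete their neighbors. Sections 3 and 4 obtain laminarity by a second extremal argument, applied to modules of $S$.

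## 2. Conventions and two tools

Let $G=(V,E)$ have $n\ge 2$ vertices. For $X\subseteq V$, let $N[X]$ be its closed neighborhood and $N(X)=N[X]\setminus X$. Sets $X,Y$ *touch* if $N[X]\cap Y\ne\emptyset$. Disjoint sets are *complete* to each other if all edges between them are present, and *anticomplete* if none is. A set is *anticonnected* if it induces a connected subgraph of the complement of $G$.

"A $P_4$" means a vertex set inducing $P_4$, and a set is $P_4$-free if it contains none. Two sets *overlap* if they intersect and neither contains the other. A family is *laminar* if no two members overlap. The *$J$-trace* of a vertex or set $X$ is $N[X]\cap J$. Sequences may have repeated entries.

To *guess* an object means to branch over all possibilities. Our algorithms list objects with a property that can be tested in polynomial time, and they discard outputs that fail the test. So it suffices to bound the running time and exhibit one successful branch.

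**Lemma 6.** Let $\ell\ge2$ and $m=4\ell-3$. Let $G[Z]$ be $\ell P_4$-free, and let $Q_1,\dots,Q_m$ be a sequence of $P_4$'s in $Z$. Let $U$ be the set of vertices of $Z$ that lie in $N[Q_i]$ for at most one index $i$. Then $G[U]$ is $(\ell-1)P_4$-free.

*Proof.* An induced $(\ell-1)P_4$ in $U$ has $m-1$ vertices, so it avoids some $N[Q_i]$. Adding $Q_i$ gives an induced $\ell P_4$ in $Z$. ∎

We use a theorem of Alon [1]: if a finite family of unions of $d$ closed real intervals has no $s+1$ pairwise disjoint members, then some set of at most $2d^2s$ points meets every member.

**Lemma 7.** Let $J$ be independent, $X\subseteq V$ and $m\geq2$. Suppose that the $J$-traces of the vertices of $X$ form a laminar family, and that no sequence of $m$ $P_4$'s in $X$ has pairwise disjoint $J$-traces. Then $X\setminus N(D)$ is $P_4$-free for some $D\subseteq J$ with $|D|\le32m$.

*Proof.* Every $P_4$ in $X$ has a nonempty trace, since otherwise we could repeat it $m$ times. By laminarity, we can identify $J$ with $\{1,\dots,|J|\}$ so that the trace of each vertex of $X$ consists of consecutive integers. The trace of a $P_4$ in $X$ is then a union of at most four integer intervals.

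Replace each integer interval by its convex hull in $\mathbb R$; this preserves disjointness. Apply Alon's theorem with $d=4$ and round the points down. We obtain $D\subseteq J$, of size at most $32m$, meeting $N[Q]$ for every $P_4$ $Q\subseteq X$. A vertex of $D\cap N[Q]$ has a neighbor in $Q$, because $P_4$ has no isolated vertex. As $D$ is independent, this neighbor lies in $N(D)$. ∎

## 3. Neighborhoods in a cograph

We will use the following observation.

> **(1)** Let $Y$ be $P_4$-free, let $u\in Y$, and let $M\subseteq N(u)\cap Y$ be anticonnected. Then each $y\in Y\setminus N[u]$ is complete or anticomplete to $M$.

Indeed, otherwise there are nonadjacent $x,x'\in M$ such that $y$ is adjacent to $x$ but not to $x'$, and $y\,x\,u\,x'$ is a $P_4$.

Throughout Sections 3 and 4, fix a $P_4$-free set $S\subseteq V$. A *module* is a nonempty set $M\subseteq S$ such that every vertex of $S\setminus M$ is complete or anticomplete to $M$. Two disjoint modules are complete or anticomplete to each other.

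A vertex $u\in V$ is *compatible* if $S\cup\{u\}$ is $P_4$-free. In particular, all vertices of $S$ are compatible. The *parts* of a compatible vertex $u$ are the maximal nonempty anticonnected subsets of $N(u)\cap S$. They partition $N(u)\cap S$ and are pairwise complete. By (1), every part is a module.

A part $M$ of $u$ is a *loose part of $u$* if some vertex
$$c\in S\setminus\bigl(N[u]\cup N[M]\bigr)$$
is adjacent to every vertex of $N(M)\cap S$. We call $c$ a *witness*.

**Lemma 8.** If $M$ is a loose part of $u$, then $u\notin S$ and $N(u)\cap S=N[M]\cap S$.

*Proof.* Let $c$ be a witness. Since $u\in N(M)$ is not adjacent to $c$, we have $u\notin S$. The other parts of $u$ are complete to $M$, so $N(u)\cap S\subseteq N[M]$. Conversely, if $z\in N(M)\cap S$ were not adjacent to $u$, then $u\,b\,z\,c$ would be a $P_4$ in $S\cup\{u\}$ for any $b\in M$. ∎

**Lemma 9.** Let $M,M'$ be overlapping parts of compatible vertices $u,u'$, respectively. Then $M$ is a loose part of $u$, $M'$ is a loose part of $u'$, and $M\cup M'\cup\{u,u'\}$ contains a $P_4$.

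*Proof.* As $M'$ is anticonnected, there are nonadjacent $b\in M\cap M'$ and $c\in M'\setminus M$. Since $M$ is a module, $c$ is anticomplete to $M$. Every vertex of $(N[u]\cap S)\setminus M$ is complete to $M$, so $c\notin N[u]$. Symmetrically, some $c'\in M\setminus M'$ is anticomplete to $M'$ and lies outside $N[u']$.

Let $z\in N(M)\cap S$. Then $z$ is adjacent to $c'$, so $z\notin M'$. It is also adjacent to $b\in M'$, and hence to $c$. Thus $c$ is a witness for $M$. Symmetrically, $c'$ is a witness for $M'$.

Finally, $u\ne u'$, since only $u'$ is adjacent to $c$. If $uu'\in E$, then $c'\,u\,u'\,c$ is a $P_4$. Otherwise $c'\,u\,b\,u'$ is one. ∎

**Lemma 10.** Let $J\subseteq S$ be independent. Let $X$ be a set of compatible vertices such that no two loose parts of vertices of $X$ overlap. Then the $J$-traces of the vertices of $X$ form a laminar family. In particular, this holds for $X=S$.

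*Proof.* By Lemma 9, the family of all parts of vertices of $X$ is laminar. The trace of $x\in X\cap J$ is a singleton. A nonempty trace of $x\in X\setminus J$ is an independent subset of $N(x)\cap S$. It therefore lies in one part $M$ of $x$, and equals $M\cap J$. So the traces are laminar. By Lemma 8, vertices of $S$ have no loose parts. ∎

Let $\mathcal M$ be the family of all loose parts of compatible vertices. It has at most $n^2$ members and can be computed in polynomial time. For $M\in\mathcal M$ define
$$B(M)=\{x\in N[M]: N[x]\cap S\subseteq N[M]\}.$$
Then $M\subseteq B(M)$, and $M\subseteq M'$ implies $B(M)\subseteq B(M')$. By Lemma 8, $u\in B(M)$ whenever $M$ is a loose part of $u$.

Two sets $M,M'\in\mathcal M$, possibly equal, *conflict* if $B(M)\cup B(M')$ contains a $P_4$. Conflict is *monotone*: it persists when either set is replaced by a superset in $\mathcal M$. A subfamily of $\mathcal M$ is *conflict-free* if no two of its members, equal or distinct, conflict. It is *scattered* if it is conflict-free and no two distinct members touch.

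**Lemma 11.** If $M,M'\in\mathcal M$ do not conflict, then one of the following holds:

- one of them contains the other;
- they are disjoint and complete to each other;
- $B(M)$ and $B(M')$ do not touch.

*Proof.* By Lemma 9, they do not overlap. So we may assume that they are disjoint and anticomplete. The definition of $B$ then gives $B(M)\cap N[M']=\emptyset$ and $B(M')\cap N[M]=\emptyset$. In particular, $B(M)$ and $B(M')$ are disjoint.

Suppose that $x\in B(M)$ is adjacent to $x'\in B(M')$. Then $x\notin M$ and $x'\notin M'$. So $x$ has a neighbor $y\in M$, and $x'$ has a neighbor $y'\in M'$. Now $y\,x\,x'\,y'$ is a $P_4$, which gives a conflict. ∎

**Lemma 12.** Let $I$ be independent and $J=I\cap S$. Suppose that $S\cup I$ and $V\setminus N[J]$ are both $P_4$-free. Then the family $\mathcal T$ of loose parts of vertices of $I$ is scattered.

*Proof.* Let $M$ be a loose part of $v\in I$. By Lemma 8, $N[M]\cap S=N(v)\cap S$, which avoids $J$. Hence $B(M)\subseteq V\setminus N[J]$. It follows that $\mathcal T$ is conflict-free.

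Let $M\ne M'$ be loose parts of $v,v'\in I$, with witnesses $c,c'$. Suppose that they touch. By Lemma 11 and symmetry, there are two cases.

Suppose $M\subsetneq M'$. Then $v\ne v'$. Apply (1) with $Y=S\cup I$ and $u=v'$. Since $v$ has a neighbor in $M'$, it is complete to $M'$. This contradicts the maximality of the part $M$ of $v$.

Suppose $M$ is complete to $M'$. Then $c$ is complete to $M'$, so $c\in N(M')\cap S$. Thus $c$ is adjacent to $c'$ and, by Lemma 8, to $v'$. In particular $v\ne v'$. Symmetrically, $c'$ is adjacent to $v$. So $v\,c'\,c\,v'$ is a $P_4$ in $S\cup I$, a contradiction. ∎

## 4. Covering scattered families

For $\mathcal A\subseteq\mathcal M$, write $Z(\mathcal A)=\bigcup_{A\in\mathcal A}B(A)$.

**Lemma 13.** Given $G$, $S$ and $\mathcal A\subseteq\mathcal M$ such that $G[Z(\mathcal A)]$ is $\ell P_4$-free, one can list in time $n^{O(\ell^2)}$ conflict-free subfamilies of $\mathcal A$ so that every scattered $\mathcal T\subseteq\mathcal A$ is contained in one of them.

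*Proof.* We use induction on $\ell$. For $\ell=1$, output $\mathcal A$. Let $\ell\ge2$, put $m=4\ell-3$, and fix a scattered $\mathcal T\subseteq\mathcal A$.

Call $A\in\mathcal A$ *safe* if it conflicts with no member of $\mathcal T$. All members of $\mathcal T$ are safe. It suffices to construct, in some branch, a family $\mathcal C$ of safe sets that contains $\mathcal T$. We then output the members of $\mathcal C$ that conflict with no member of $\mathcal C$. This family is conflict-free and contains $\mathcal T$.

One branch takes $\mathcal C=\mathcal A$, so assume that some member of $\mathcal A$ is unsafe. Call the inclusion-minimal unsafe members *critical*. For each critical $M$, fix $T_M\in\mathcal T$ conflicting with $M$, and fix a $P_4$
$$Q_M\subseteq B(M)\cup B(T_M).$$

> **(2)** Suppose that $M$ is critical, that $T\in\mathcal T$ does not conflict with $M$, and that $B(T)$ touches $Q_M$. Then $T\subsetneq M$, or $T$ is complete to $M$.

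Indeed, $T\ne T_M$, so $B(T)$ does not touch $B(T_M)$ by Lemma 11. Hence it touches $B(M)$. By monotonicity $M\not\subseteq T$, since $T$ is safe and $M$ is not. Lemma 11 now gives (2).

**Step 1: an extremal sequence.** For a sequence $\mathbf M=(M_1,\dots,M_m)$ of critical sets, define
$$\begin{aligned}
\mathcal L(\mathbf M)&=\{A\in\mathcal A: A\subsetneq M_i\text{ for some }i\},\\
\mathcal U(\mathbf M)&=\{A\in\mathcal A: B(A)\text{ touches }Q_{M_i}\text{ for at most one index }i\},\\
\operatorname{cov}(\mathbf M)&=\mathcal T\cap\bigl(\mathcal L(\mathbf M)\cup\mathcal U(\mathbf M)\bigr).
\end{aligned}$$
Choose $\mathbf M$ to maximize $|\operatorname{cov}(\mathbf M)|$. Choose $T_0\in\mathcal T$, outside $\operatorname{cov}(\mathbf M)$ if possible. Guess $T_0$, the sets $M_i$ and the paths $Q_{M_i}$. Put
$$\mathcal L=\mathcal L(\mathbf M)\cup\{T_0\},\qquad \mathcal U=\mathcal U(\mathbf M),\qquad \mathcal J=\operatorname{cov}(\mathbf M)\cup\{T_0\}.$$
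The algorithm can compute $\mathcal L$ and $\mathcal U$. The family $\mathcal J$ is used only in the analysis. Every member of $\mathcal L$ is safe, by the minimality of critical sets.

By Lemma 6, $G[Z(\mathcal U)]$ is $(\ell-1)P_4$-free. Apply the algorithm recursively to $\mathcal U$, and guess from its output a conflict-free family $\mathcal K_0\supseteq\mathcal T\cap\mathcal U$. Compute
$$\mathcal K=\mathcal L\cup\{A\in\mathcal K_0: A\text{ conflicts with no member of }\mathcal L\}.$$
The members of $\mathcal L$ are safe, $\mathcal K_0$ is conflict-free, and $\mathcal J\subseteq\mathcal T\cap(\mathcal L\cup\mathcal K_0)$. Therefore:

> **(3)** $\mathcal J\subseteq\mathcal K$, and no member of $\mathcal K$ conflicts with a member of $\mathcal J$.

**Step 2: the critical sets that $\mathcal J$ does not detect.** Let $\mathcal D$ be the family of critical sets that conflict with no member of $\mathcal J$. For $M\in\mathcal D$ let
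$$\rho(M)=\{T\in\mathcal J:T\text{ is complete to }M\}.$$

We claim that no sequence $\mathbf M'=(M'_1,\dots,M'_m)$ in $\mathcal D$ has pairwise disjoint sets $\rho(M'_i)$. Suppose one does. Then $\mathcal D\ne\emptyset$, so $\mathcal J\ne\mathcal T$, and therefore $T_0\notin\operatorname{cov}(\mathbf M)$. Let $T\in\mathcal J\setminus\mathcal L(\mathbf M')$. By (2), $B(T)$ touches $Q_{M'_i}$ only if $T\in\rho(M'_i)$, which holds for at most one $i$. So $T\in\mathcal U(\mathbf M')$. Hence $\mathcal J\subseteq\operatorname{cov}(\mathbf M')$, contradicting the choice of $\mathbf M$. This proves the claim. In particular, every $\rho(M)$ is nonempty.

The sets $\rho(M)$ are also laminar. Otherwise, take
$$T_1\in\rho(M)\setminus\rho(M'),\qquad T_2\in\rho(M)\cap\rho(M'),\qquad T_3\in\rho(M')\setminus\rho(M).$$
The modules $M'$ and $T_1$ are disjoint, because $T_2$ is complete to the first and anticomplete to the second. They are not complete to each other, so they are anticomplete. Likewise $M$ is anticomplete to $T_3$. Pick $t_i\in T_i$, $z\in M$ and $z'\in M'$. Then $t_1\,z\,z'\,t_3$ or $t_1\,z\,t_2\,z'$ is a $P_4$ in $S$, a contradiction.

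Thus the distinct inclusion-minimal sets $\rho(M)$ are pairwise disjoint, and there are fewer than $m$ of them. Choose one element from each. This gives $\mathcal P\subseteq\mathcal J$ with $|\mathcal P|<m$ such that every $M\in\mathcal D$ is complete to some member of $\mathcal P$. Guess $\mathcal P$ and compute
$$\mathcal A'=\{A\in\mathcal A:A\cap N(T)=\emptyset\text{ for all }T\in\mathcal P\}.$$
Since $\mathcal T$ is scattered, $\mathcal T\subseteq\mathcal A'$. Moreover:

> **(4)** If $A\in\mathcal A'$ conflicts with no member of $\mathcal J$, then $A$ is safe.

Indeed, an unsafe such $A$ contains a critical set $M$. By monotonicity, $M\in\mathcal D$. So $M\subseteq N(T)$ for some $T\in\mathcal P$, contrary to $A\in\mathcal A'$.

**Step 3: the safe family.** By (3) and (4), the family $\mathcal K'=\mathcal K\cap\mathcal A'$ contains $\mathcal J$ and consists of safe sets. Compute
$$\mathcal C=\{A\in\mathcal A':A\text{ conflicts with no member of }\mathcal K'\}.$$
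Since the members of $\mathcal K'$ are safe, $\mathcal T\subseteq\mathcal C$. Since $\mathcal J\subseteq\mathcal K'$, every member of $\mathcal C$ is safe by (4). This is the required family.

**Running time.** We guess $O(\ell)$ members of $\mathcal A$, $m$ $P_4$'s in $Z(\mathcal A)$, and one output of a recursive call. By Lemma 6, that call satisfies the hypothesis for $\ell-1$ in every branch. So the running time satisfies $t(\ell)\le n^{O(\ell)}t(\ell-1)$, which gives $n^{O(\ell^2)}$. ∎

## 5. Proof of Theorem 1

We use induction on $k$. If $G$ is $P_4$-free, output $V$. Otherwise $k\ge2$. Put $m=4k-3$ and fix an independent set $I$.

**Step 1: an extremal sequence.** For a sequence $\mathbf Q$ of $m$ $P_4$'s, let $U(\mathbf Q)$ be the set given by Lemma 6 with $Z=V$. Guess a sequence $\mathbf Q$ maximizing $|I\cap U(\mathbf Q)|$, and write $U=U(\mathbf Q)$. The graph $G[U]$ is $(k-1)P_4$-free. From the output of a recursive call, guess a $P_4$-free set $S_0$ with
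$$I\cap U\subseteq S_0\subseteq U.$$
One branch outputs $S_0$, which succeeds if $I\subseteq U$. Otherwise, guess $v_0\in I\setminus U$ and put
$$S_1=(S_0\setminus N(v_0))\cup\{v_0\},\qquad J=I\cap S_1=(I\cap U)\cup\{v_0\}.$$
The set $S_1$ is $P_4$-free, since $v_0$ is isolated in it. Furthermore:

> **(5)** No sequence of $m$ $P_4$'s in $G$ has pairwise disjoint $J$-traces.

Indeed, such a sequence $\mathbf Q'$ would satisfy $J\subseteq U(\mathbf Q')$, contradicting the choice of $\mathbf Q$. Applying (5) to constant sequences shows that $V\setminus N[J]$ is $P_4$-free.

**Step 2: making $I$ compatible.** By Lemma 10, applied with $S_1$ in place of $S$, the $J$-traces of the vertices of $S_1$ are laminar. Vertices of $I\setminus S_1$ have empty $J$-trace. By (5) and Lemma 7, there is $D\subseteq J$ with $|D|\le32m$ such that $(S_1\cup I)\setminus N(D)$ is $P_4$-free.

Guess $D$ and put $S=S_1\setminus N(D)$. Since $I\cap N(D)=\emptyset$, the set $S\cup I$ is $P_4$-free and $I\cap S=J$.

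**Step 3: making the traces laminar.** Apply the definitions of Section 3 to this set $S$. By Lemma 12, the loose parts of vertices of $I$ form a scattered family $\mathcal T$. Run Lemma 13 with $\mathcal A=\mathcal M$ and $\ell=k$, and guess from its output a conflict-free family $\mathcal C\supseteq\mathcal T$.

Let $X$ be the set of compatible vertices all of whose loose parts belong to $\mathcal C$. Then $I\subseteq X$. By Lemma 11, no two members of $\mathcal C$ overlap. So, by Lemma 10, the $J$-traces of the vertices of $X$ are laminar.

**Step 4: piercing.** By (5) and Lemma 7, there is $D'\subseteq J$ with $|D'|\le32m$ such that $X\setminus N(D')$ is $P_4$-free. Guess $D'$ and output $X\setminus N(D')$. This set contains $I$.

The algorithm never needs to know $I$ or $J$. It guesses $O(k)$ vertices, one output of a recursive call, and one of the $n^{O(k^2)}$ outputs of Lemma 13. Its running time therefore satisfies $t(k)\le n^{O(k^2)}t(k-1)$, which gives $n^{O(k^3)}$. ∎

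## 6. Two colors: proof of Theorem 2

The reduction in this section is due to Galby, Lima, Munaro and Nikabadi [10]. We include a proof for completeness.

For $P_4$-free sets $F_1,F_2\subseteq V$, define a graph $R(F_1,F_2)$ as follows. It has a vertex $v^i$, with the weight of $v$, whenever $v\in F_i$ and $i\in L(v)$. The vertices $v^i$ form *layer* $i$. Its edges are $u^iv^i$ for $uv\in E$ and the *cross edges* $v^1v^2$, whenever both ends exist. Its independent sets correspond, with equal weight, to list-colored induced subgraphs of $G$ whose $i$-th color class lies in $F_i$.

**Lemma 14** ([10]). The graph $R(F_1,F_2)$ is perfect.

*Proof.* By the Strong Perfect Graph Theorem [6], it suffices to exclude induced odd cycles of length at least five and their complements.

Let $C$ be an induced cycle of length at least five. The layers are $P_4$-free, so $C$ uses a positive even number of cross edges. These form a matching. Deleting them splits $C$ into induced paths within layers, each with one or two edges. A one-edge path $u^iv^i$ would put the 4-cycle $u^1v^1v^2u^2$ inside $C$, which is impossible. So all these paths have two edges, and $C$ is even.

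The 5-cycle is self-complementary. The complement of a cycle of length at least seven is connected and has every edge in a triangle. Cross edges lie in no triangle, so an induced copy of this graph would lie in one layer. But it contains a $P_4$. ∎

Compute $\mathcal F$ by Theorem 1. For each $(F_1,F_2)\in\mathcal F^2$, find a maximum-weight independent set of $R(F_1,F_2)$. This takes polynomial time in perfect graphs [12]. Return the best solution found. The two color classes of an optimal solution lie in members of $\mathcal F$, so the result is optimal. ∎

## 7. Hardness and the dichotomy

**Proof of Theorem 3.** It suffices to treat $r=3$. Maximum Independent Set is NP-hard on graphs $\Gamma$ given with a proper 3-coloring $\gamma$. Indeed, subdividing every edge of a graph twice raises its independence number by exactly its number of edges [20], and the resulting graph has an evident 3-coloring.

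Construct $G$ on the vertex set $V(\Gamma)\cup E(\Gamma)$. Give $x\in V(\Gamma)$ the list $\{\gamma(x)\}$, and give $e=xy\in E(\Gamma)$ the list $\{\gamma(x),\gamma(y)\}$. Join each $e$ to its two ends. Also join every two vertices whose lists are disjoint; these edges impose no coloring constraint. The set $E(\Gamma)$ is independent in $G$, since any two 2-subsets of $\{1,2,3\}$ intersect.

*The graph $G$ is $(P_4+P_2)$-free.* It suffices to show that $V(\Gamma)\subseteq N[Q]$ for every $P_4$ $Q$ of $G$. This is clear if $Q$ contains two vertices of $V(\Gamma)$ of different colors.

Otherwise all vertices of $Q\cap V(\Gamma)$ have the same color $i$, and $Q$ alternates between $V(\Gamma)$ and $E(\Gamma)$. So some $e\in Q\cap E(\Gamma)$ has two neighbors of color $i$. This forces $i\notin L(e)$, so $e$ is adjacent to all vertices of color $i$. The other vertices of $V(\Gamma)$ are complete to $Q\cap V(\Gamma)$.

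*The optimum is $|E(\Gamma)|+\alpha(\Gamma)$.* A set $F$ is list-colorable exactly when it contains no triple $\{x,y,e\}$ with $e=xy\in E(\Gamma)$. If such a set omits $e=xy$, we can add $e$ and delete $x$ if it is present. This preserves feasibility and does not decrease $|F|$. So some optimal set contains $E(\Gamma)$. A set containing $E(\Gamma)$ is feasible exactly when its remaining vertices are independent in $\Gamma$. ∎

**Proof of Theorem 4.** The polynomial cases follow from Theorem 2, [9] and [13].

OCT is a special case of $\mathrm{MLCIS}_r$ for every $r\ge2$. By [4, 8], all these problems are NP-hard unless $H$ is a disjoint union of paths with no induced $P_6$ or $P_5+P_2$. Such a graph is an induced subgraph of $kP_4$ or of $P_5+kP_1$ for some $k$. This proves part 1.

If an induced subgraph of $kP_4$ is not covered by the polynomial cases of part 2, then it has a component $P_4$ and another component with an edge. So it contains an induced $P_4+P_2$, and Theorem 3 applies. ∎

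## 8. List 3-Coloring: proof of Theorem 5

Compute $\mathcal F$ by Theorem 1. For each $(F_1,F_2,F_3)\in\mathcal F^3$, restrict the list of every vertex $v$ to $\{i\in L(v):v\in F_i\}$. The original instance is colorable if and only if one of the restricted instances is. Every restricted instance has the following property.

> **(6)** No $P_4$ has a color common to all four of its lists.

So Theorem 5 follows from the next lemma, which holds for arbitrary graphs.

**Lemma 15.** List 3-Coloring is polynomial-time solvable on instances satisfying (6).

*Proof.* We repeatedly apply reductions. Each one rejects correctly, or produces an equivalent instance by deleting vertices or shrinking lists. Thus (6) is preserved, and there are $O(n)$ reductions.

If a list is empty, reject. If $L(v)=\{i\}$, remove $i$ from the lists of the neighbors of $v$, and delete $v$. These two rules take priority, so we may assume that every list has size at least two. Call a 2-element list a *pair*, and call a vertex *full* if its list is $\{1,2,3\}$.

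> **(7)** Let $c$ be full, let $a,a'\in N(c)$ be nonadjacent, and let $b\notin N[c]$ be adjacent to exactly one of them. Then $L(a),L(a'),L(b)$ are the three distinct pairs.

Indeed, these four vertices form a $P_4$, so $L(a)\cap L(a')\cap L(b)=\emptyset$ by (6). In particular, nonadjacent neighbors of $c$ with equal lists have the same neighbors outside $N[c]$.

Apply the following rules, in which $c$ is any full vertex.

- **R1.** If $G[N(c)]$ is not bipartite, reject. If two vertices on the same side of a component of $G[N(c)]$ have different lists, replace both lists by their intersection.
- **R2.** If two adjacent neighbors of $c$ have the same pair as their list, remove that pair of colors from $L(c)$.
- **R3.** If distinct nonadjacent vertices $u,v$ satisfy $N(u)\subseteq N(v)$ and $L(v)\subseteq L(u)$, delete $u$.
- **R4.** If $N[c]$ is a component of $G$, solve it by trying each color for $c$ and using 2-SAT. Then delete it or reject.
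- **R5.** Delete $c$ if $|N(c)|\le2$. Also delete $c$ if at most two distinct lists occur on $N(c)$ and neighbors of $c$ with equal lists are nonadjacent.

R1 is valid because only two colors can appear on $N(c)$. In R3, $u$ can copy the color of $v$. R2, R4 and the first case of R5 are clear.

For the second case of R5, take a coloring of $G-c$ and partition $N(c)$ into classes by list. Choose one representative per class, choosing adjacent ones if there is an edge between the classes. Recolor every vertex of $N(c)$ with the color of its representative. By (7), the coloring remains proper. Now a color is free for $c$.

**Claim.** If no rule applies, every full vertex $c$ has $N(c)=\{a,e,d\}$, where $ae$ is the only edge among these three vertices, $L(a)$ and $L(d)$ are distinct pairs, and $L(e)$ is either the third pair or $\{1,2,3\}$.

*Proof of the claim.* Consider a component of $G[N(c)]$ with an edge. By R1, it is bipartite and the lists are constant on each side. So all its lists share a color. By (6) it is $P_4$-free, and hence complete bipartite. By (7), two vertices on the same side would have equal lists and equal neighborhoods in $G$, and R3 would apply. Therefore $G[N(c)]$ has maximum degree at most one.

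By R4, some $b\notin N[c]$ has a neighbor in $N(c)$. By R3, $b$ also has a non-neighbor in $N(c)$. Split $N(c)$ into two nonempty groups according to adjacency to $b$. By R5, $|N(c)|\ge3$, so some two vertices in different groups are nonadjacent. By (7), we may rename colors so that $L(b)=\{1,2\}$. Every vertex with a non-neighbor in the other group then has list $\{1,3\}$ or $\{2,3\}$.

If only these two lists occurred on $N(c)$, then R2 or R5 would apply. So some $e\in N(c)$ has list $\{1,2\}$ or $\{1,2,3\}$. It is complete to the other group, which is therefore a single vertex $a$.

The set $W=N(c)\setminus\{a,e\}$ is nonempty, lies in the group of $e$, and is anticomplete to $\{a,e\}$. By (7), after possibly exchanging colors 1 and 2, we have $L(a)=\{1,3\}$, and all vertices of $W$ have list $\{2,3\}$. By R2, $W$ is independent. By (7) and R3, it consists of a single vertex $d$. This proves the claim.

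Suppose that the vertex $e$ in the claim is full. Applying the claim to $e$ gives $N(e)=\{a,c,d'\}$, with $d'$ nonadjacent to $c$. The lists of $d,c,e,d'$ share a color, so (6) forces $dd'\in E$.

Every coloring of $G-\{c,e\}$ now extends to $G$. Indeed, we must assign to $c$ and $e$ the two colors not used on $a$. Both assignments can fail only if $d$ and $d'$ have the same color, which is impossible. So we delete $c$ and $e$ and resume the reductions.

When the process ends, no two full vertices are adjacent. A coloring of the non-full vertices extends to $G$ exactly when no full vertex sees all three colors. Consider a full vertex, and name the colors so that its neighbors have
$$L(a)=\{1,3\},\qquad L(e)=\{1,2\},\qquad L(d)=\{2,3\}.$$
It sees all three colors exactly when $(a,e,d)$ is colored $(1,2,3)$ or $(3,1,2)$. Since $ae$ is an edge, the first event is equivalent to "$a$ has color 1 and $d$ has color 3". The second is equivalent to "$e$ has color 1 and $d$ has color 2".

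All remaining constraints therefore involve two vertices with two available colors each. They form a 2-SAT instance, which can be solved in polynomial time. ∎
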